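# Domains with an automorphism orbit accumulating at a point of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a domain in $\mathbb C^{n+1}$ with an automorphism orbit accumulating at a smooth pseudoconvex boundary point of finite type is biholomorphic to a weighted homogeneous polynomial model. No further condition is imposed on the point, the orbit, or the rest of the boundary. As a consequence, the classification conjectured by Bedford and Pinchuk holds for all smoothly bounded pseudoconvex domains of finite type.

## 1. Introduction

Let $\Omega\subset\mathbb C^{n+1}$, $n\ge1$, be a domain, possibly unbounded. Let $M$ be the set of boundary points near which $\Omega$ is one side of a $C^\infty$ hypersurface, is pseudoconvex, and has finite D'Angelo type. A point $\xi\in\partial\Omega$ is an *orbit accumulation point* if $g_j(a)\to\xi$ for some $a\in\Omega$ and $g_j\in\operatorname{Aut}\Omega$.

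A *model* is a domain
$$\Omega_P=\{(z,w)\in\mathbb C^n\times\mathbb C:\operatorname{Re}w>P(z)\}.$$
Here $P$ is a plurisubharmonic (psh) polynomial without pluriharmonic terms. It is homogeneous of weight 1 when $z_i$ has weight $1/(2m_i)$, for some positive integers $m_i$.

**Theorem A.** *Suppose that $\xi\in M$ is an orbit accumulation point. Then there are a model $\Omega_P$, of finite type at $0$, and a biholomorphism $F:\Omega\to\Omega_P$ that extends near $\xi$ to a $C^\infty$ diffeomorphism up to the boundary, with $F(\xi)=0$. Moreover, $\Omega$ is biholomorphic to the ball if and only if $\xi$ is strongly pseudoconvex.*

**Theorem B.** *Let $\Omega$ be a smoothly bounded pseudoconvex domain of finite type with noncompact automorphism group. Then $\Omega$ is biholomorphic to*
$$\{|w|^2+P(z)<1\},\qquad P(z)=\sum_{\operatorname{wt}\nu=\operatorname{wt}\nu'=1/2}c_{\nu\nu'}z^\nu\bar z^{\nu'},$$
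*where $P$ is as above and $P(z)>0$ for $z\ne0$.*

### Previous results

Equivalence to a model was known under each of the following additional hypotheses.

* The point is strongly pseudoconvex (Wong [26], Rosay [23]).
* The dimension is two (Bedford–Pinchuk [1], Berteloot [7]).
* The Levi form has corank at most one (Bedford–Pinchuk [2], Do–Ninh [13]).
* The domain is convex (Bedford–Pinchuk [3], Gaussier [14]).
* The point is $h$-extendible and the orbit is nontangential (Rong–Zhang [22]) or $\Lambda$-nontangential (Ninh–Nguyen [19]).
* The point is strongly $h$-extendible and the orbit is uniformly $\Lambda$-tangential (Ninh–Nguyen–Nguyen [20, Theorem 1.1]). In this case $\Omega$ is the ball.
* The domain is bounded, pseudoconvex and of finite type, and has at least two orbit accumulation points (Zimmer [27]; see also S.-Y. Kim [17]).

Theorem A removes all these hypotheses. Combined with [20], it also shows that the tangential orbits considered in [20, Theorem 1.1] occur only at strongly pseudoconvex points.

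Bedford and Pinchuk [3, §1] conjectured the normal form in Theorem B for smoothly bounded domains, and proved it for convex domains of finite type. We retain the finite type assumption. Whether it is automatic at an orbit accumulation point is the Greene–Krantz conjecture, which we do not address.

### Method

The main task is to find an automorphism that contracts at a boundary point. As in the work of Bedford and Pinchuk, normal translations produce a holomorphic vector field $X$. In §3 we show that $X$ vanishes to order exactly two at a boundary point.

If there is no contraction, we show in §4 that an orbit point at depth $\epsilon$ can be moved a distance $L\sqrt\epsilon$ parallel to the boundary, for any fixed $L$, while staying close to the orbit. This contradicts the order of vanishing of $X$. A contraction then yields the model, following Kim and Yoccoz [16].

## 2. Preliminaries

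Throughout, we assume the hypothesis of Theorem A. Put $N=n+1$ and $G=\operatorname{Aut}\Omega$. Fix a ball $B_0\Subset\Omega$ with center $a$.

We write $\delta$ for the boundary distance, $\kappa$ for the Kobayashi–Royden metric, $K$ for the Bergman kernel, $\Pi$ for the Bergman projection, and $Jf=\det df$. Sequences of maps on $\Omega$ need only be defined on each compact set for large $j$. Their convergence, and the symbol $o(\cdot)$, are locally uniform unless stated otherwise.

*Standard coordinates* at $p\in M$ are unitary affine coordinates $x=(z,w)$, $w=u+iv$, in which $p=0$ and, near $0$,
$$\Omega=\{r>0\},\qquad r=u-\phi(z,v),\qquad \phi(0)=0,\quad d\phi(0)=0 .$$
We put $e=(0,1)$.

We use the following known facts for $p\in M$.

**(F1)** There is a smoothly bounded pseudoconvex domain $D\subset\Omega$ of finite type that agrees with $\Omega$ near $p$ [4]. It has these properties.

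* The Bergman projection $\Pi_D$ and the canonical solution operator $T_D$ for $\bar\partial$ are pseudolocal [10, 18]. That is, for balls $B\Subset B'$, each $C^k(D\cap B)$ norm of the output is controlled by some $C^l(D\cap B')$ norm and the $L^2(D)$ norm of the input.
* $\Pi_D(C_c^\infty(D))$ is dense in $A^\infty(D)=\mathcal O(D)\cap C^\infty(\overline D)$ [6].
* Near $p$, $K_D(x,x)\ge c\,\delta(x)^{-2}$ [21], and $\kappa_D(x;Y)\ge c|Y|\delta(x)^{-\alpha}$ for some $\alpha\in(0,1]$ [11].
* There is a psh peak function at $p$, continuous on $\overline D$ [9, 25].

**(F2)** Let $f_j:\omega\to\Omega$ be holomorphic maps on a domain $\omega$. If $f_j(x_j)\to p$ with $x_j$ in a compact subset of $\omega$, then $f_j\to p$. Under our standing hypothesis, $\Omega$ is taut ([7, Proposition 2.1], [13, Proposition 2.2]).

Thus $\Omega$ is pseudoconvex and hyperbolic, and $G$ is a Lie group acting properly. Its Lie algebra $\mathfrak g$ consists of the holomorphic vector fields that are complete in real time. By (F2), the Kobayashi estimate passes to $\Omega$. Near $p$,
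$$c|Y|\delta(x)^{-\alpha}\le\kappa(x;Y)\le |Y|/\delta(x).\tag{1}$$

Add a small multiple of $|x-p|^2$ to the peak function and take the maximum with a suitable constant. This gives a bounded psh function on $\Omega$ that is uniformly strictly psh near $p$.

### Boundary regularity

The next lemma is a variant of the localization theorem of Hsiao, Huang and Li [15].

**Lemma 1.** *Let $p\in M$.*

(a) *For $f\in C_c^\infty(\Omega)$, the function $\Pi f$ is smooth on $\Omega\cup M$. In particular, so is $K(\cdot,y)$. As $y\to p$, $K(\cdot,y)$ converges to a holomorphic function $k_p$, and $|k_p|\le C\delta^{-m}$ near $p$ for some $m$.*

(b) *Suppose that the $f_j$ are bounded in $L^2(\Omega)$, vanish on a fixed neighborhood of $p$, and have supports leaving every compact set. Then $\Pi f_j\to0$ uniformly near $p$.*

(c) *The 1-jets at $p$ of the functions $K(\cdot,y)$ span all holomorphic 1-jets. In particular, $k_p\not\equiv0$.*

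(d) *Near $p$, $c\,\delta(x)^{-2}\le K(x,x)\le C\delta(x)^{-2N}$.*

*Proof.* Take small balls $B\Subset B'$ about $p$, and a cutoff $0\le\chi\le1$ with small support, equal to 1 on $B'$. Hörmander's estimate with the bounded weight above gives
$$\|(I-\Pi)(\chi h)\|\le C\|h\|_{L^2(D\setminus B')},\qquad h\in A^2(D).$$
So for $f\in L^2(\Omega)$, the functional
$$h\mapsto\langle h,\chi(f-\Pi f)\rangle_D=\langle(I-\Pi)(\chi h),f\rangle_\Omega$$
is represented by some $\sigma\in L^2(D)$ that vanishes on $B'$ and has $\|\sigma\|\le C\|f\|$. On $D\cap B'$ we obtain
$$\Pi f-\Pi_Df=T_D(\Pi f\,\bar\partial\chi)-\Pi_D\big(\sigma+(1-\chi)f\big).$$
Pseudolocality gives, for every $k$,
$$\|\Pi f-\Pi_Df\|_{C^k(\Omega\cap B)}\le C_k\|f\|_{L^2(\Omega)}.\tag{2}$$

We have $K(\cdot,y)=\Pi\theta_y$, where $\theta_y$ is a radial bump function of mass 1 and radius $\min(1,\delta(y)/2)$ about $y$. This gives (a). In (b), $\Pi f_j$ tends weakly to 0 and is bounded in $C^1$ near $p$. For the lower bound in (d), apply (2) to $K_D(\cdot,x)$ extended by zero. The upper bound is elementary.

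For (c), suppose that a nonzero 1-jet functional $\ell$ at $p$ annihilates every $K(\cdot,y)$. It then annihilates $\Pi(C_c^\infty(\Omega))$. By (2), $|\ell(\Pi_Df)|\le C\|f\|$ for $f\in C_c^\infty(D)$. So the antiholomorphic function $y\mapsto\ell(K_D(\cdot,y))$ lies in $L^2(D)$.

By density, $\ell$ is $L^2$-bounded on $A^\infty(D)$. Applying $\ell$ also to the products $(x_i-p_i)h$, we see that evaluation at $p$ is $L^2$-bounded on $A^\infty(D)$.

For small $s>0$, put $y=p+se$ and $h_s=\Pi_D(\chi K_D(\cdot+se,y))\in A^\infty(D)$. Then $\|h_s\|\le K_D(y,y)^{1/2}$, while pseudolocality of $T_D$ gives
$$h_s(p)=K_D(y,y)+O(K_D(y,y)^{1/2}).$$
Letting $s\to0$ gives a contradiction. ∎

The next proof uses the method of Bell and Ligocka [6].

**Lemma 2.** (a) *Let $f:\Omega\to\Omega'$ be biholomorphic, where $\Omega'$ is $\Omega$ or a ball. Suppose that $x_j\to p\in M$ and $f(x_j)\to q$, where $q$ lies in $M$ or in the sphere, respectively. Then $f$ extends near $p$ to a diffeomorphism up to the boundary.*

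(b) *Every $Z\in\mathfrak g$ is smooth on $\Omega\cup M$, and $\operatorname{Re}Z$ is tangent to $M$.*

*Proof.* (a) Let $K'$ be the kernel of $\Omega'$. By Lemma 1(c), choose $y_0$ with $K'(q,y_0)\ne0$ and $K(p,f^{-1}y_0)\ne0$. Then choose $y_1,\dots,y_N$ so that
$$\Theta=\big(K'(\cdot,y_i)/K'(\cdot,y_0)\big)_{i=1}^N$$
extends to a diffeomorphism near the closure of a small ball $B'$ about $q$.

By the transformation rule for the kernel, $\Theta\circ f$ is smooth up to the boundary near $p$. Its value at $p$ is $\Theta(q)$. So for a small ball $B$ about $p$, the connected set $f(\Omega\cap B)$ misses $\partial B'$. It meets $B'$, and hence lies in $B'$. Thus $f=\Theta^{-1}\circ(\Theta\circ f)$ is smooth near $p$. The same argument applies to $f^{-1}$.

(b) Differentiating the transformation rule for $\Pi$ along the flow of $Z$ gives $(Z+\operatorname{div}Z)K(\cdot,y)\in\Pi(C_c^\infty(\Omega))$. By the quotient rule, $Z\Theta$ is smooth up to $M$ for each chart $\Theta$ as above. Hence so is $Z$. Completeness forces tangency. ∎

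The following is a local version of a convergence theorem of Bell [5].

**Lemma 3.** *Let $g_j\in G$ and $g_j\to q\in M$. Suppose that $p\in M$ is not a cluster point of $g_j^{-1}(a)$. Then $g_j\to q$ and $Jg_j\to0$ uniformly on a neighborhood of $p$ in $\Omega$.*

*Proof.* Choose $y$ and a small ball $B'$ about $q$ with $|K(\cdot,y)|\ge c$ on $\Omega\cap B'$. By (F2), Lemma 1(b) applies to $(\theta_y\circ g_j)Jg_j$. The projection of this function is $K(g_j(\cdot),y)Jg_j$. So there are $s_j\to0$ such that $|Jg_j(x)|\le s_j$ whenever $x$ is near $p$ and $g_j(x)\in B'$.

At such points, Lemma 1(d) gives $\delta(g_jx)\le C(s_j\delta(x))^{1/N}$. By (1),
$$\|dg_j(x)\|\le Cs_j^{\alpha/N}\delta(x)^{\alpha/N-1}.$$
Every point near $p$ is joined by a segment parallel to $e$ to a fixed compact set, on which $g_j\to q$. Integrate the last bound along these segments, starting from the compact set. For large $j$, their images never leave $B'$, and their lengths tend uniformly to 0. ∎

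### Contractions

We say that $g\in G$ *fixes* $p\in M$ if it extends as in Lemma 2 with $g(p)=p$. In standard coordinates, we then have $w\circ dg(p)=\mu(g)w$ for some $\mu(g)>0$. We call $g$ a *contraction at $p$* if, in addition, all eigenvalues of $dg(p)$ have modulus less than 1. In that case $g^k\to p$ on $\Omega$, by (F2).

**Lemma 4.** *Let $p\in M$ and $g,g_j\in G$.*

(a) *If $g^k(x)\to p$ and $\delta(g^kx)$ decays exponentially for some $x\in\Omega$, then $g$ is a contraction at $p$.*

(b) *If $g$ fixes $p$ and $\mu(g)<1$, then $g$ is a contraction at $p$.*

(c) *If $g_j\to p$ and $p$ is not a cluster point of $g_j^{-1}(a)$, then for large $j$, $g_j$ is a contraction at some point of $M$.*

*Proof.* (a) By Lemma 2, $g$ fixes $p$. By (1), $\|dg^k(x)\|\le C\vartheta^k$ for some $\vartheta<1$. The matrix $dg^k(x)$ is the product of the invertible matrices $dg(g^ix)$, which tend to $dg(p)$.

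Suppose that $dg(p)$ has eigenvalues of modulus at least 1, and fix $\vartheta'\in(\vartheta,1)$. For large $i$, the matrices $dg(g^ix)$ preserve a thin cone about the corresponding spectral subspace. In an adapted norm they multiply lengths in this cone by at least $\vartheta'$. This is a contradiction.

(b) Extend $g$ smoothly across $M$. Since $dr_p$ is an eigencovector with eigenvalue $\mu(g)<1$, the strong stable manifold of $p$ is transverse to $M$. It therefore contains a point of $\Omega$, and (a) applies.

(c) By Lemma 3, there is a small ball $B$ about $p$ such that, for large $j$, the map $g=g_j$ sends $\Omega\cap B$ into itself with $|Jg|\le1/2$. Then $K(g^kx,g^kx)\ge c\,4^k$ on $\Omega\cap B$, so $\delta(g^kx)$ decays exponentially. By (1), so does $\|dg^k\|$, locally uniformly on $\Omega\cap B$. Joining $x$ to $g(x)$ by a path in $\Omega\cap B$ shows that $g^k(x)$ is a Cauchy sequence. Now apply (a). ∎

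### An inequality from pseudoconvexity

Work in standard coordinates, and let $\mathcal L$ denote the complex Hessian. Put
$$\beta=\arctan\phi_v=\arg r_w,\qquad\text{where } 2r_w=1+i\phi_v .$$
Part (a) below is the construction of Diederich and Fornæss [12]. Part (b) is a quantitative relative of the Boas–Straube observation [8] that D'Angelo's form is closed on the Levi null space.

**Lemma 5.** (a) *For $0<\eta<1$ and large $A$, the function $\psi_\eta=-(r\exp(-A|x|^2))^\eta$ is psh on $\Omega$ near $0$.*

(b) *For $\psi=\psi_{1/2}$ we have, on $\Omega$ near $0$,*
$$|\mathcal L\beta(Y)|^2\le C|Y|^2\,|\psi|\,\mathcal L\psi(Y).$$

*Proof.* Let $\hat Y=Y-(\partial r(Y)/r_w)e$ and $\Lambda=\mathcal L\phi(\hat Y)$. The level sets of $r$ are translates of $M$, so $\Lambda\ge0$.

Put $b=|\partial r(Y)|/r$ and $\Phi=-\log r+A|x|^2$. For $|x|\le1/A$,
$$\frac{\mathcal L\psi_\eta(Y)}{\eta|\psi_\eta|}=\mathcal L\Phi(Y)-\eta|\partial\Phi(Y)|^2\ge\frac\Lambda r+(1-\eta)b^2-Cb|Y|+(A-1)|Y|^2,$$
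with $C$ independent of $A$. For large $A$, the right side is at least $\Lambda/r+(1-\eta)b^2/2$. This proves (a), and also gives
$$\Lambda+|\partial r(Y)|^2\le C|\psi|\,\mathcal L\psi(Y).\tag{3}$$

Keep $Y$ fixed and put $\sigma=\partial\phi_v(\hat Y)$. Differentiating $\partial r(\hat Y)=0$ in $v$ gives $\partial_v\hat Y=(\sigma/r_w)e$. Since $\phi_{\bar w}=\frac i2\phi_v$,
$$\partial_v\Lambda=\mathcal L\phi_v(\hat Y)-\frac{2\phi_v|\sigma|^2}{1+\phi_v^2}=(1+\phi_v^2)\,\mathcal L\beta(\hat Y).$$
The function $\Lambda$ is nonnegative, and it and its derivatives are $O(|Y|^2)$. Glaeser's inequality for nonnegative functions therefore gives $|\partial_v\Lambda|^2\le C|Y|^2\Lambda$.

Finally, $|\mathcal L\beta(Y)-\mathcal L\beta(\hat Y)|\le C|Y||\partial r(Y)|$. Together with (3), this proves (b). ∎

## 3. The limit vector field

In this section $g_j\in G$, with $g_j\to q\in M$ and $g_j^{-1}\to p\in M$. We allow $p=q$. In standard coordinates at $q$, and for $g(a)$ near $q$, define
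$$\epsilon(g)=\min_{\overline B_0}r\circ g,\qquad X_g=\epsilon(g)\,(dg)^{-1}e .$$
Put $\epsilon_j=\epsilon(g_j)$, $r_j=(r\circ g_j)/\epsilon_j$, and $\varphi_j=(\psi\circ g_j)/\sqrt{\epsilon_j}$. The functions $\varphi_j=-(1+o(1))\sqrt{r_j}$ are psh.

**Proposition 6.** *After passing to a subsequence, the following hold.*

(a) *The functions $r_j$ and $1/r_j$ are locally uniformly bounded, and $\nabla r_j$ is bounded in $L^1_{\rm loc}$.*

(b) *$X_{g_j}$ converges to a vector field $X$ without zeros. Its flow $S_t$ maps $\Omega$ into itself for $\operatorname{Re}t\ge0$. In particular, $iX\in\mathfrak g$.*

(c) *The function $k_p$ has no zeros, and $(k_p\circ S_t)JS_t=k_p$. Moreover, $S_t\to p$ as $\operatorname{Re}t\to+\infty$.*

(d) *There is a positive, locally bounded, plurisuperharmonic function $U$ on $\Omega$ with $U\circ S_t=U+\operatorname{Re}t$. Near $p$ it satisfies $U|X|\le C\delta^\alpha$.*

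Since this applies to every subsequence, (a) holds for the whole sequence.

*Proof.* **The flow.** We have $\varphi_j<0$ and $\max_{\overline B_0}\varphi_j\to-1$. So a subsequence converges, in $L^1_{\rm loc}$ and almost everywhere, to a psh function. The limit is at most $-1$ on $B_0$, hence negative everywhere. By Hartogs' lemma, the $r_j$ are locally uniformly bounded below by positive constants. Also $r_j\to U$ almost everywhere, with $U$ finite almost everywhere.

The flow of $X_{g_j}$ is
$$S_{j,t}(x)=g_j^{-1}(g_j(x)+\epsilon_jte),\qquad\text{and}\qquad r_j\circ S_{j,t}=r_j+\operatorname{Re}t+o(1).$$
If $r_j\ge c$ on $\omega\Subset\Omega$, this flow is defined for $x\in\omega$, bounded $t$ with $\operatorname{Re}t>-c/2$, and large $j$.

Since $S_{j,0}=\mathrm{id}$, tautness gives a subsequence converging jointly in $(x,t)$. The limit $S_t$ is the flow of $X=\lim X_{g_j}$, so each $S_t$ is injective. Passing to the limit in measure gives $U\circ S_t=U+\operatorname{Re}t$ almost everywhere. Hence $X\not\equiv0$.

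**Proof of (c).** Choose $y$ with $K(q,y)\ne0$. The identity
$$Jg_j(x)\,K(g_jx,y)=K(x,g_j^{-1}y)\,\overline{Jg_j^{-1}(y)}\tag{4}$$
shows that constant multiples of $Jg_j$ converge to $k_p$. By Hurwitz's theorem, $k_p$ has no zeros. The identity $(Jg_j\circ S_{j,t})JS_{j,t}=Jg_j$ gives $(k_p\circ S_t)JS_t=k_p$.

Let $\operatorname{Re}t_j\to\infty$. Suppose that a subsequence of $S_{t_j}$ converges to a map $S:\Omega\to\Omega$. Then $JS$ has no zeros, so $S$ is open. But $\kappa(S_tx;X)\le1/\operatorname{Re}t$, so $X\circ S=0$, which is impossible. Hence $S_{t_j}$ is compactly divergent.

Define $f_j=(\theta_a/JS_{t_j})\circ S_{t_j}^{-1}$, extended by zero. These functions have constant $L^2$ norm, and
$$\Pi f_j=\overline{JS_{t_j}(a)}\,K(\cdot,S_{t_j}a),\qquad\text{so}\qquad \Pi f_j(p)=\overline{k_p(a)}\ne0 .$$
By Lemma 1(b) and (F2), no subsequence of $S_{t_j}(a)$ can stay away from $p$. This proves (c).

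**Conclusion.** By (c), $X$ has no zeros. We also have
$$\kappa(x;X_{g_j})=\epsilon_j\kappa(g_jx;e)\le2/r_j(x).\tag{5}$$
Hyperbolicity now bounds $r_j$ above on compact sets. Locally uniformly bounded psh functions have gradients bounded in $L^1_{\rm loc}$. Applying this to $\varphi_j$ proves (a).

By Lemma 5(a), $-U^\eta$ is psh as a distribution for every $\eta<1$. Hence so is $-U$. Choose the plurisuperharmonic representative of $U$. The functional equation then holds everywhere. Finally, (1) and (5) give $U|X|\le C\delta^\alpha$ almost everywhere near $p$, and then everywhere near $p$ by lower semicontinuity. ∎

By Lemma 2, $X$ is smooth up to $M$.

**Proposition 7.** *In standard coordinates at $p$,*
$$X=O(|x|^2),\qquad Xw=-c(X)\,w^2+O(|x|^3),$$
*where $c(X)$ is real and nonzero.*

*Proof.* **Step 1: a small ball on which $U$ is large.** Let $\gamma(t)=S_t(a)$. For each $\eta<1$, the function $-\psi_\eta\circ\gamma$ is positive and superharmonic on a right half-plane. It is therefore at least $c_\eta/t$ for large real $t$. Hence
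$$\delta(\gamma(t))\ge t^{-1-o(1)}\qquad(t\to+\infty).\tag{6}$$

From now on $t$ is real and large. Proposition 6(c), Lemma 1(a) and (6) give $|JS_t(a)|\ge ct^{-2m}$. The maps $S_t$ are uniformly bounded on $B_0$. By the quantitative inverse function theorem, $S_t(B_0)$ contains the ball $\Delta_t$ with center $\gamma(t)$ and radius $t^{-m'}$, for a fixed $m'\ge1$. On $\Delta_t$ we have $U\ge t$.

**Step 2: propagation.** Fix a small $R>0$. Let $\mathbb B_t\subset\Omega$ be the ball of radius $R$ tangent to $M$ at the point nearest to $\gamma(t)$. Its center is $o_t=Re+O(|\gamma(t)|)$.

Let $-\mathcal G_t$ be the pluricomplex Green function of $\mathbb B_t$ with pole $\gamma=\gamma(t)$. The explicit formula on the ball gives
$$\frac{(R^2-|x-o_t|^2)(R^2-|\gamma-o_t|^2)}{2\,|R^2-\langle x-o_t,\gamma-o_t\rangle|^2}\le\mathcal G_t(x)\le\log\frac{2R}{|x-\gamma|}.$$
On each complex line through $\gamma$, the function $\mathcal G_t$ is harmonic away from the pole. The minimum principle on these lines gives
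$$U\ge\frac{ct}{\log t}\,\mathcal G_t\qquad\text{on }\mathbb B_t\setminus\Delta_t.\tag{7}$$

Since $U(o_t)$ is bounded, (7) gives $\delta(\gamma(t))\le C\log t/t$. Proposition 6(d) then gives $|\gamma'(t)|\le Ct^{-1}(\log t/t)^\alpha$. As $\gamma(t)\to0$, integration yields $|\gamma(t)|\le t^{-\alpha/2}$.

**Step 3: the Taylor expansion.** Put $\rho=t^{-\alpha/4}$, so that $|\gamma(t)|\le\rho^2$. For $x=(z,\rho)$ with $|z|^2\le R\rho$, we have $x\notin\Delta_t$ and
$$R^2-|x-o_t|^2\ge R\rho/2,\qquad |R^2-\langle x-o_t,\gamma-o_t\rangle|\le C\rho .$$
By (6) and (7), $U(x)\ge\rho^{-1+o(1)}$. By Proposition 6(d),
$$|X(z,\rho)|\le\rho^{1+\alpha-o(1)}=o(\rho)\qquad(|z|^2\le R\rho,\ \rho\to0).$$

The Taylor series of $X$ at $0$ is holomorphic. The last estimate excludes constant terms, linear terms, and terms quadratic in $z$. Thus
$$X=w\,Q(z,w)+O(|x|^3),$$
where $Q$ is a linear vector field.

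Since $iX\in\mathfrak g$, we have $\operatorname{Im}(Xr)=0$ on $M$. The quadratic part of this identity says that the $w$-component of $Q(z,iv)$ is purely imaginary for all $z$ and $v$. So this component is $-c(X)w$, with $c(X)$ real.

**Step 4: $c(X)\neq0$.** Suppose that $c(X)=0$. The flow of $wQ$ then preserves $w$ and is affine in $z$, so it is complete. The fields $\rho^{-2}X(\rho\,\cdot)$ converge to $wQ$ on $\{\operatorname{Re}w>0\}$.

Fix $T>0$. For small $\rho$, every point with $|x-\rho e|\le\rho/2$ therefore flows backward in $\Omega$ for time $T/\rho$. Hence $U\ge T/\rho$ at these points.

These points include an arc of length at least $\rho$ of the circle $\{z=0,\ |w-R|=R-\rho\}$. The mean value inequality gives $U(Re)\ge T/(2\pi R)$. Since $T$ is arbitrary, this is a contradiction. ∎

## 4. Existence of a contraction

**Proposition 8.** *Some element of $G$ is a contraction at a point of $M$.*

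Assume throughout this section that there is no such element. Use standard coordinates at $\xi$.

### 4.1. A bound along the orbit

By Lemma 4(c) and (F2), $g_j\to\xi$ implies $g_j^{-1}\to\xi$. Thus §3 applies to every such sequence, with $p=q=\xi$.

For $g\in G$ we also have $g_jg\to\xi$, so $g^{-1}(g_j^{-1}a)\to\xi$. By Lemma 2, every $g\in G$ fixes $\xi$. Lemma 4(b), applied to $g$ and $g^{-1}$, gives $\mu(g)=1$.

Let $\mathcal X$ be the cluster set of $X_g$ as $g(a)\to\xi$. By Proposition 6, it is a nonempty compact subset of the finite-dimensional space $i\mathfrak g$. The Taylor coefficient $c(X)$ depends linearly on $X$. By Proposition 7, $|c|$ is bounded below on $\mathcal X$ by a positive constant.

Fix $X=\lim X_{g_j}\in\mathcal X$, and let $g\in G$. The field $g^*X_{g_j}$ is a positive multiple of $X_{g_jg}$. Hence $g^*X=\lambda X'$ for some $\lambda>0$ and $X'\in\mathcal X$. Comparing quadratic terms gives
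$$\lambda c(X')=c(g^*X)=\mu(g)c(X)=c(X).$$
Therefore $\{g^*X:g\in G\}$ is bounded.

Put $h=Xr$, so that $h\circ g=(g^*X)(r\circ g)$. Proposition 6(a) holds for every sequence tending to $\xi$. So there is a constant $C_0$ such that, whenever $g(a)$ is close enough to $\xi$,
$$r(ga)\le C_0\,\epsilon(g),\qquad\int_{B_0}|h\circ g|\le C_0\,\epsilon(g).\tag{8}$$
On the other hand, Proposition 7 gives
$$h=-\tfrac12c(X)\,w^2+O(|x|^3).\tag{9}$$

### 4.2. Long translations

**Lemma 9.** *Let $g_j\to\xi$. There are holomorphic functions $H_j\to0$ with the following property. For real $\tau$, put*
$$\zeta_{j,\tau}=i\tau\exp(-iH_j)+\tfrac12\phi_{vv}(0)\tau^2,\qquad F_{j,\tau}=g_j+\zeta_{j,\tau}e .$$
*Then for every fixed $L>0$, uniformly for $|\tau|\le L\sqrt{\epsilon_j}$,*
$$r\circ F_{j,\tau}=r\circ g_j+o(\epsilon_j).\tag{10}$$
*In particular, these maps send any given compact set into $\Omega$ for large $j$.*

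*Proof.* Put $b_j=(\beta\circ g_j)/\sqrt{\epsilon_j}$. We have $dg_j\to0$, and the $\varphi_j$ are locally uniformly bounded. Pulling back Lemma 5(b) gives
$$|dd^cb_j|^2\le o(1)\,\Delta\varphi_j .$$
The measures $\Delta\varphi_j$ have locally bounded mass. By Lelong's monotonicity formula, their mass on balls $B(x,s)$ is $O(s^{2N-2})$, locally uniformly. With the Cauchy–Schwarz inequality, this gives
$$dd^cb_j\to0\ \text{ in }L^2_{\rm loc},\qquad\int_{B(x,s)}|\Delta b_j|\le o(1)\,s^{2N-1}.\tag{11}$$

Every compact subset of $\Omega$ lies in a contractible pseudoconvex domain $\omega\Subset\Omega$. Indeed, take the inverse image under a suitable $g\in G$ of
$$\{|z|<R,\ |v|<R,\ \phi+s<u<R\},$$
with $R$ and then $s>0$ small.

On $\omega$, the operator $dd^c$ maps the real Fréchet space $W^{2,2}_{\rm loc}$ onto the closed real $(1,1)$-forms with $L^2_{\rm loc}$ coefficients. This follows from the $dd^c$-lemma and elliptic regularity. By the open mapping theorem, there are $\sigma_j\to0$ in $W^{2,2}_{\rm loc}(\omega)$ with $dd^c\sigma_j=dd^cb_j$.

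By (11), the local Newtonian potentials of $\Delta\sigma_j$ tend uniformly to 0. The harmonic remainders tend to 0 in $L^2$, hence locally uniformly. Thus $\sigma_j\to0$ locally uniformly.

Write $\sqrt{\epsilon_j}(b_j-\sigma_j)=\operatorname{Re}H_j$ on $\omega$, with $H_j$ holomorphic and $\operatorname{Im}H_j(a)=0$. A diagonal choice over an exhaustion of $\Omega$ gives
$$H_j\to0,\qquad \operatorname{Re}H_j=\beta\circ g_j+o(\sqrt{\epsilon_j}).$$

Now use Taylor's formula
$$r(x+\zeta e)=r(x)+\operatorname{Re}(2r_w\zeta)-\tfrac12\phi_{vv}(\operatorname{Im}\zeta)^2+O(|\zeta|^3).$$
Since $\arg r_w=\beta$, the term linear in $\tau$ is $O(|\tau|\,|\beta\circ g_j-\operatorname{Re}H_j|)=o(\epsilon_j)$. The terms quadratic in $\tau$ cancel up to $o(\tau^2)$. ∎

**Lemma 10.** *Let $|\tau_j|\le L\sqrt{\epsilon_j}$. After passing to a subsequence, there are $\tilde g_j\in G$ with $\tilde g_j^{-1}\circ F_{j,\tau_j}\to\mathrm{id}$.*

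*Proof.* We first prove the following for any such sequence $\tau_j$.

*Claim. If $\tilde g_j\in G$ and $\Psi_j=\tilde g_j^{-1}\circ F_{j,\tau_j}$ converges to a map $\Psi:\Omega\to\Omega$, then $\Psi\in G$.*

By (F2), $\tilde g_j\to\xi$. By (10) and Proposition 6(a), $\epsilon(\tilde g_j)$ is comparable to $\epsilon_j$. Apply Lemma 9 to $\tilde g_j$, obtaining $\tilde\zeta_{j,\tau}$ and $\tilde F_{j,\tau}$.

The function $\operatorname{Im}\tilde\zeta_{j,\tau}$ is linear in $\tau$, with coefficient $1+o(1)$. So we can choose $\tilde\tau_j=O(\sqrt{\epsilon_j})$ such that the holomorphic function
$$\Theta_j=\zeta_{j,\tau_j}+\tilde\zeta_{j,\tilde\tau_j}\circ\Psi_j$$
is real at $a$. We have $\tilde F_{j,\tilde\tau_j}\circ\Psi_j=g_j+\Theta_je$.

Applying (10) twice gives $r(g_j+\Theta_je)=r\circ g_j+o(\epsilon_j)$. Since $\phi_v(0)=0$, it follows that
$$|\operatorname{Re}\Theta_j|\le o(1)\,|\operatorname{Im}\Theta_j|+o(\epsilon_j).$$
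Thus $\Theta_j/\epsilon_j$ tends to 0 at $a$, and eventually omits the values $\pm1$ on each compact set. By Montel's theorem this sequence is normal. Every limit has zero real part and vanishes at $a$. Hence $\Theta_j/\epsilon_j\to0$.

Put $\tilde\Psi_j=g_j^{-1}\circ\tilde F_{j,\tilde\tau_j}$. Along a subsequence, the convergence of the flows in Proposition 6 gives
$$\tilde\Psi_j(\Psi_j(x))=S_{j,\Theta_j(x)/\epsilon_j}(x)\to x .$$
By tautness, a further subsequence of $\tilde\Psi_j$ converges to a map $\tilde\Psi:\Omega\to\Omega$ with $\tilde\Psi\circ\Psi=\mathrm{id}$. Then $\Psi\circ\tilde\Psi=\mathrm{id}$ on the open set $\Psi(\Omega)$, and hence on $\Omega$. This proves the claim.

Choose $d>0$ so that the closed Kobayashi ball of radius $2d$ about $a$ is compact. Let $d_j(\tau)$ be the Kobayashi distance from $F_{j,\tau}(a)$ to the orbit $Ga$. This function is continuous, and $d_j(0)=0$.

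Suppose that $d_j(\tau_j')=d$ for infinitely many $j$, with $|\tau'_j|\le L\sqrt{\epsilon_j}$. Choose $\tilde g_j\in G$ so that $\tilde g_j^{-1}F_{j,\tau'_j}(a)$ lies in the compact ball. Tautness and the claim give a limit $\Psi\in G$ such that $\Psi(a)$ has distance $d$ from $Ga$. This is absurd.

Therefore $d_j<d$ on the whole interval $|\tau|\le L\sqrt{\epsilon_j}$, for large $j$. The same extraction at $\tau_j$ gives $\tilde g_j^{-1}F_{j,\tau_j}\to\Psi\in G$. Replace $\tilde g_j$ by $\tilde g_j\Psi$. ∎

### 4.3. Proof of Proposition 8

Fix $L>0$ and a sequence $g_j\to\xi$. Let $\tau_j=L\sqrt{\epsilon_j}$ and $F_j^\pm=F_{j,\pm\tau_j}$. By Lemma 10, along a subsequence $F_j^\pm=g_j^\pm\circ\Psi_j^\pm$, with $g_j^\pm\in G$ and $\Psi_j^\pm\to\mathrm{id}$.

By (8) and (10), $\epsilon(g_j^\pm)\le r(F_j^\pm a)\le2C_0\epsilon_j$ for large $j$. Fix a ball $B_1\Subset B_0$. By (8) and a change of variables,
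$$\limsup_j\ \epsilon_j^{-1}\int_{B_1}\big|h\circ F_j^++h\circ F_j^--2h\circ g_j\big|\le4C_0^2+2C_0 .$$
The right side does not depend on $L$.

However, $\zeta_{j,\pm\tau_j}=\pm i\tau_j(1+o(1))$ and $\zeta_{j,\tau_j}+\zeta_{j,-\tau_j}=O(\tau_j^2)$. Taylor's formula for a smooth extension of $h$, together with (9), gives
$$h\circ F_j^++h\circ F_j^--2h\circ g_j=(c(X)+o(1))\,L^2\epsilon_j .$$
Hence $|c(X)|L^2\operatorname{vol}(B_1)\le4C_0^2+2C_0$ for every $L$. This contradicts $c(X)\ne0$. ∎

## 5. Proof of Theorem A

The next lemma combines the normal form of Kim and Yoccoz [16] with the usual basin argument [24].

**Lemma 11.** *If $g$ is a contraction at $p\in M$, then $\Omega_P$ and $F$ exist as in Theorem A, with $p$ in place of $\xi$.*

*Proof.* Put $\mu=\mu(g)<1$. Starting from standard coordinates, keep $w$ and change the other coordinates linearly so that each is a generalized eigencovector of $dg(0)$. Give a coordinate with eigenvalue $\lambda$ the weight $\log|\lambda|/\log\mu>0$. Then $w$ has weight 1.

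The Taylor series of $g$ is holomorphic. Its Poincaré–Dulac normal form is a weight-preserving polynomial automorphism $\mathsf N$, and $\mathsf N^k\to0$ on $\mathbb C^N$. For every $m$ there is a polynomial map $T$, tangent to the identity, with
$$T\circ g-\mathsf N\circ T=O(|x|^m).$$

The maps $\mathsf N^{-k}$ have bounded degree and coefficients $O(C^k)$. On a small one-sided neighborhood of $0$, every $C^l$ norm of $g^k$ is $O(\vartheta^k)$, for a fixed $\vartheta<1$. So consecutive terms of the sequence $\mathsf N^{-k}Tg^k$ differ by $O(C^k\vartheta^{mk})$ in every $C^l$ norm.

For large $m$, this sequence therefore converges smoothly up to the boundary. Its limit $F$ satisfies $dF(0)=I$ and $Fg=\mathsf NF$. Since $g^k\to p$, the last equation extends $F$ to an injective holomorphic map on $\Omega$.

Let $\varrho$ define $F(M)$ near $0$, with $d\varrho(0)=du$. Then $\varrho\circ\mathsf N=b\varrho$, with $b$ smooth and $b(0)=\mu$. Multiplying $\varrho$ by the smoothly convergent product $\prod_{k\ge0}(b\circ\mathsf N^k/\mu)$, we may assume that $\varrho\circ\mathsf N=\mu\varrho$.

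On polynomials in $x,\bar x$ of weight $s$, all eigenvalues of composition with $\mathsf N$ have modulus $\mu^s$. So the Taylor series of $\varrho$ is a polynomial of weight 1. The flat remainder $\varrho'$ satisfies $\varrho'=\mu^{-k}\varrho'\circ\mathsf N^k\to0$, and hence vanishes.

A nonlinear monomial of weight 1 cannot contain $w$ or $\bar w$. Thus $\varrho=\operatorname{Re}w-P(z)$. Invariance under $\mathsf N$ gives $F(\Omega)=\{\varrho>0\}$.

Absorb the pluriharmonic terms of $P$ into $w$. Pseudoconvexity makes $P$ psh. The map $F$ has a holomorphic Taylor series, so it preserves finite type. Hence the restriction of $P$ to each coordinate axis is homogeneous, subharmonic and not harmonic. Its degree is therefore an even integer $2m_i$, and $z_i$ has weight $1/(2m_i)$. ∎

By Proposition 8, there is a contraction $f$ at some $p\in M$. Lemma 11 gives a model at $p$. It remains to find a contraction at $\xi$ itself, and then apply Lemma 11 again.

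**Case 1: $f^{-k}(a)\to\xi$.** Apply (4) to $f^k$, with $y=a$ and with $x$ chosen so that $k_\xi(x)\ne0$. Since $Jf^k(x)$ decays exponentially, so does $Jf^{-k}(a)$. By Lemma 1(d), $\delta(f^{-k}a)$ decays exponentially. By Lemma 4(a), $f^{-1}$ is a contraction at $\xi$.

**Case 2: a subsequence of $f^{-k}(a)$ stays away from $\xi$.** For $x\in M$, put
$$d(x)=\dim_{\mathbb R}\{Z(x):Z\in\mathfrak g\}.$$
This function is lower semicontinuous. It is preserved by the boundary extensions of Lemma 2.

Take $g_j\to\xi$. The translations $w\mapsto w+it$ of the model move $p$ along a curve in $M$. After passing to a subsequence, some point $p'$ of this curve is not a cluster point of $g_j^{-1}(a)$. By Lemmas 3 and 2, $g_j$ extends to $p'$ for large $j$, and $g_j(p')\to\xi$. Hence $d(\xi)\le d(p)$.

By the same lemmas, some power $f^k$ extends to $\xi$ and maps it to a point $q\in M$ as close to $p$ as we wish. The dilations of the model move $q$ along a curve $q(s)\to p$, $0\le s<\infty$. This curve has finite length and stays near $p$. Along it, $d(q(s))=d(\xi)\le d(p)$.

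Choose $Z_1,\dots,Z_{d(p)}\in\mathfrak g$ independent at $p$. Their values span all values of $\mathfrak g$ at each $q(s)$. Consequently
$$q'(s)=\sum a_i(s)Z_i(q(s)),\qquad\int_0^\infty|a_i(s)|\,ds<\infty .$$
The time-dependent field $\sum a_i(s)Z_i$ generates a path $\Gamma_s$ in $G$ that converges to some $\Gamma\in G$. Gronwall's inequality gives $|\Gamma_s(x)-q(s)|\le C|x-q|$ for $x\in\Omega$ near $q$. So $\Gamma(x)\to p$ as $x\to q$.

By Lemma 2, $\Gamma f^k$ extends diffeomorphically from $\xi$ to $p$. Conjugating $f$ by this map gives a contraction at $\xi$.

**The ball.** If $\xi$ is strongly pseudoconvex, then every $m_i=1$ and $P$ is a positive definite Hermitian form. So $\Omega$ is biholomorphic to the ball. The converse follows from Lemma 2(a). ∎

## 6. Proof of Theorem B

By Cartan's theorem there is an orbit accumulation point $\xi$. Let $F:\Omega\to\Omega_P$ be given by Theorem A, and let $f$ be a contraction at $\xi$. A subsequence of $f^{-k}$ converges to a point of $\partial\Omega=M$. Thus §3 applies, with $p=\xi$, and gives a field $X$ with $c(X)\neq0$.

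We now adapt the analysis of weight-one vector fields in [3, §3]. Take the weight-one part of the Taylor series of $F_*X$ at $0$. After multiplication by a real constant, it has the form
$$X_1=(-w^2+wq_1(z)+q_2(z))\,\partial_w+w\mathcal A+\mathcal B .$$
Here $\mathcal A$ and $\mathcal B$ are polynomial vector fields in $z$, of weights 0 and 1.

By homogeneity, $X_1$ inherits the tangency condition
$$\operatorname{Im}X_1(\operatorname{Re}w-P)=0\qquad\text{for }w=P(z)+iv .$$
Compare the coefficients of $v$, and then the terms without $v$. In each case separate the pluriharmonic terms. This gives $q_1=q_2=0$ and
$$\mathcal AP+\bar{\mathcal A}P=-2P,\qquad(\mathcal B-\bar{\mathcal B})P=-PW,\qquad W:=\mathcal AP-\bar{\mathcal A}P.\tag{12}$$

Write $P=\sum f_\nu(z)\bar z^\nu$, and let $V$ be the span of the $f_\nu$. Each nonzero $f_\nu$ is homogeneous, with weight in $(0,1)$. Since $P$ is real, $P\in V\otimes\bar V$. The first equation in (12) then gives $\mathcal AP\in V\otimes\bar V$, and so $W\in V\otimes\bar V$.

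Every monomial of $\bar{\mathcal B}P$ has antiholomorphic weight greater than 1. Comparing coefficients of $\bar z^\nu$ in the second equation therefore expresses $\mathcal Bf_\nu$ as a sum of products $f'f''$ of homogeneous elements of $V$, with
$$\operatorname{wt}f'+\operatorname{wt}f''=1+\operatorname{wt}f_\nu .$$
Both factors have weight greater than $\operatorname{wt}f_\nu$. By descending induction on the weight, every element of $V$ is annihilated by a power of $\mathcal B$.

Hence $P$ and $W$ are annihilated by powers of the derivation $\mathcal D=\mathcal B-\bar{\mathcal B}$. For a nonzero polynomial $h$ with this property, put $\deg_{\mathcal D}h=\max\{k:\mathcal D^kh\ne0\}$. This degree is additive on products and is lowered by $\mathcal D$. So $\mathcal DP=-PW$ forces $W=0$. Thus $\mathcal AP=-P$, that is, $\mathcal Af_\nu=-f_\nu$.

Put $\mathcal R=\mathcal A+\sum m_i^{-1}z_i\partial_{z_i}$. This field has weight zero, so it is complete. It satisfies
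$$\operatorname{Re}\mathcal RP=0,\qquad\mathcal Rf_\nu=(2\operatorname{wt}f_\nu-1)f_\nu .$$
Its real flow acts by automorphisms of $\Omega_P$ that fix $(0,1)$. Isotropy groups are compact, so the orbits of this flow are bounded. Therefore $\operatorname{wt}f_\nu=1/2$ whenever $f_\nu\ne0$. This is the asserted form of $P$.

Let $m=\prod m_i$. Then
$$P(\zeta^{m/m_1}z_1,\dots,\zeta^{m/m_n}z_n)=|\zeta|^{2m}P(z).$$
Plurisubharmonicity gives $P\ge0$, and finite type gives $P(z)>0$ for $z\neq0$. Finally, the map
$$(z,w)\longmapsto\Big(\frac{z_1}{(1-w)^{1/m_1}},\dots,\frac{z_n}{(1-w)^{1/m_n}},\frac{1+w}{1-w}\Big)$$
sends $\{|w|^2+P(z)<1\}$ biholomorphically onto $\Omega_P$. ∎

## References

1. E. Bedford, S. Pinchuk, *Domains in $\mathbb C^2$ with noncompact groups of holomorphic automorphisms*, Math. USSR Sb. 63 (1989).
2. E. Bedford, S. Pinchuk, *Domains in $\mathbb C^{n+1}$ with noncompact automorphism group*, J. Geom. Anal. 1 (1991).
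3. E. Bedford, S. Pinchuk, *Domains in $\mathbb C^{n+1}$ with noncompact automorphism group. II*, arXiv:math/9203201.
4. S. Bell, *Differentiability of the Bergman kernel and pseudo-local estimates*, Math. Z. 192 (1986).
5. S. Bell, *Compactness of families of holomorphic mappings up to the boundary*, Lecture Notes in Math. 1268 (1987).
6. S. Bell, E. Ligocka, *A simplification and extension of Fefferman's theorem on biholomorphic mappings*, Invent. Math. 57 (1980).
7. F. Berteloot, *Characterization of models in $\mathbb C^2$ by their automorphism groups*, Internat. J. Math. 5 (1994).
8. H. Boas, E. Straube, *De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\bar\partial$-Neumann problem*, J. Geom. Anal. 3 (1993).
9. D. Catlin, *Global regularity of the $\bar\partial$-Neumann problem*, Proc. Sympos. Pure Math. 41 (1984).
10. D. Catlin, *Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains*, Ann. of Math. 126 (1987).
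11. S. Cho, *A lower bound on the Kobayashi metric near a point of finite type in $\mathbb C^n$*, J. Geom. Anal. 2 (1992).
12. K. Diederich, J. E. Fornæss, *Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions*, Invent. Math. 39 (1977).
13. Do Duc Thai, Ninh Van Thu, *Characterization of domains in $\mathbb C^n$ by their noncompact automorphism groups*, Nagoya Math. J. 196 (2009).
14. H. Gaussier, *Characterization of convex domains with noncompact automorphism group*, Michigan Math. J. 44 (1997).
15. C.-Y. Hsiao, X. Huang, X. Li, *Localization of Bergman kernels and the Cheng–Yau conjecture on real analytic pseudoconvex domains*, arXiv:2604.05542.
16. K.-T. Kim, J.-C. Yoccoz, *CR manifolds admitting a CR contraction*, arXiv:0807.0482.
17. S.-Y. Kim, *Domains with hyperbolic orbit accumulation boundary points*, J. Geom. Anal. 22 (2012).
18. J. J. Kohn, *Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions*, Acta Math. 142 (1979).
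19. Ninh Van Thu, Nguyen Quang Dieu, *Some properties of $h$-extendible domains in $\mathbb C^{n+1}$*, arXiv:1907.00152.
20. Ninh Van Thu, Nguyen Thi Kim Son, Nguyen Quang Dieu, *Pinchuk scaling method on domains with non-compact automorphism groups*, arXiv:2208.05766.
21. T. Ohsawa, K. Takegoshi, *On the extension of $L^2$ holomorphic functions*, Math. Z. 195 (1987).
22. F. Rong, B. Zhang, *On $h$-extendible domains and associated models*, C. R. Math. Acad. Sci. Paris 354 (2016).
23. J.-P. Rosay, *Sur une caractérisation de la boule parmi les domaines de $\mathbb C^n$ par son groupe d'automorphismes*, Ann. Inst. Fourier 29 (1979).
24. J.-P. Rosay, W. Rudin, *Holomorphic maps from $\mathbb C^n$ to $\mathbb C^n$*, Trans. Amer. Math. Soc. 310 (1988).
25. N. Sibony, *Une classe de domaines pseudoconvexes*, Duke Math. J. 55 (1987).
26. B. Wong, *Characterization of the unit ball in $\mathbb C^n$ by its automorphism group*, Invent. Math. 41 (1977).
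27. A. Zimmer, *The automorphism group and limit set of a bounded domain I: the finite type case*, arXiv:1712.10249.
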